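# Optimal Auctions for Three Correlated Bidders Are Uncomputable

Claude

*Autonomous unpublished manuscript*

**Abstract.** An optimal auction sells an item so as to maximise the expected revenue under a known prior on the bidders' values. Myerson solved this problem for independent values. Its extension to correlated values, under dominant strategies and ex post individual rationality, is a long-standing problem. For priors of finite support it is a linear program, and it becomes NP-hard if the auction must be deterministic. In this paper we consider priors with a piecewise constant density. We show that with three bidders it is undecidable whether a given revenue can be attained, for randomised as well as for deterministic auctions. We also construct a single prior for which optimal auctions exist but none is computable. Both results hold for pairwise independent, identically distributed values whose joint density is arbitrarily close to a product. The number of bidders cannot be lowered: with two bidders the problem is decidable, and some optimal auction is semialgebraic.

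## 1 Introduction

The sale of one item to bidders with private values is the basic model of mechanism design. Myerson [12] showed that for independent values an optimal auction allocates the item according to ironed virtual values. For correlated values, Crémer and McLean [4] showed that the seller can often extract the whole surplus, but their mechanisms may charge a bidder more than her value. It is therefore customary to ask for auctions that are truthful in dominant strategies and ex post individually rational. Myerson's solution extends to this setting under regularity and affiliation assumptions [15], and Ronen [14] gave an auction that always earns half of the optimum. No exact solution is known in general.

Papadimitriou and Pierrakos [13] and Dobzinski, Fu, and Kleinberg [6] studied the problem algorithmically. For priors of finite support, an optimal randomised auction can be found in polynomial time [6]. An optimal deterministic auction can be found in polynomial time for two bidders, and is NP-hard to find for three [13, 3]. For priors with a density, which is Myerson's own setting, there is an approximation scheme for two bidders [13]. Guo, Liu, and Conitzer [8] recently noted that attempts at an exact characterisation have stalled, and proposed a numerical approach. The known hardness results, however, concern only deterministic auctions, and they exclude neither an exact algorithm nor a finite description of the optimum.

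In this paper we determine for which numbers of bidders an exact solution is possible, for densities that are constant on finitely many rational polytopes. With three bidders, no algorithm decides whether a given revenue is attainable, and there is a prior without any computable optimal auction. This happens arbitrarily close to one fixed i.i.d. prior, for which a second-price auction with a reserve is optimal. With two bidders, the same question is decidable, and some optimal auction has finitely many algebraic pieces.

We are not aware of an earlier undecidability result for this auction model. Our reduction passes through a packing problem that is dual to a transportation problem with three two-dimensional marginals. Closely related are the universality theorem of De Loera and Onn [5] for finite problems of this kind, and the fractal optimal plan that Gladkov, Kolesnikov, and Zimin [7] found for a continuous one.

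## 2 Preliminaries

All polytopes and affine maps are rational. We write $|T|$ for the Lebesgue measure of $T$, and $z^+$ for $\max(z,0)$. For a profile $v\in\mathbb R_{\ge0}^n$ we write $v_{-i}$ for the values of the bidders other than $i$. Fixing $v_{-i}$ gives an *$i$-line*. A set or function is *$\mathbb Q$-semialgebraic* if it is semialgebraic with rational coefficients. We use the standard cell decompositions of semialgebraic sets [2].

**Definition 1 (Priors and auctions).** A *polyhedral prior* is a probability density $f$ on $\mathbb R_{\ge0}^n$ that is a finite rational linear combination of indicators of polytopes. An *auction* is a tuple $q$ of Borel functions $q_i:\mathbb R_{\ge0}^n\to[0,1]$ such that $\sum_iq_i\le1$ and each $q_i$ is nondecreasing in $v_i$. It is *deterministic* if every $q_i$ is $\{0,1\}$-valued.

Here $q_i(v)$ is the probability that bidder $i$ wins. By [12], these are exactly the allocation rules that can be made truthful in dominant strategies, and the largest ex post individually rational payments are $v_iq_i(v)-\int_0^{v_i}q_i(s,v_{-i})\,ds$. In other words, on each $i$-line bidder $i$ faces a random price, possibly infinite, with distribution function $q_i(\cdot,v_{-i})$. The expected revenue is
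$$\mathrm{Rev}(q)=\sum_i\iint R_i(p,v_{-i})\;q_i(dp,v_{-i})\,dv_{-i},\qquad R_i(p,v_{-i})=p\int_p^\infty f(s,v_{-i})\,ds .$$
An auction is *optimal* if it maximises $\mathrm{Rev}$. Fubini's theorem gives the usual virtual value bound.

**Lemma 2.** Let $\psi_1,\dots,\psi_n$ be integrable functions with $R_i(p,v_{-i})\le\int_p^\infty\psi_i(s,v_{-i})\,ds$ for all $p\geq 0$ and almost all $v_{-i}$. Then $\mathrm{Rev}(q)\le\int\sum_i\psi_iq_i$ for every auction $q$.

## 3 The Revenue Problem

The *revenue problem* asks, given a polyhedral prior and a rational $K$, whether some auction has revenue at least $K$. The *deterministic revenue problem* asks the same for deterministic auctions.

We call an auction *computable* if an algorithm approximates $\int_Bq_i$ to any requested precision, given $i$ and a rational box $B$. This is a weak requirement. It holds, for instance, whenever $q$ can be effectively approximated in $L^1$ on bounded sets.

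For finite supports the situation is well understood.

**Theorem 3 (Known results [6, 13]).** For an explicitly given prior of finite support:

1. An optimal auction can be computed in polynomial time. With two bidders it can be chosen deterministic.
2. With three bidders, computing an optimal deterministic auction is NP-hard.

Let $\pi=\mathbf 1_{[0,16]}+18\cdot\mathbf 1_{[2,3]}$, which has integral $34$. Fix any rational $\varepsilon\in(0,\frac12]$. A polyhedral prior for three bidders is *almost independent* if the values are pairwise independent, each has density $\pi/34$, and the joint density is within a factor $1\pm\varepsilon$ of the product density. We prove the following three theorems.

**Theorem 4.** The revenue problem and the deterministic revenue problem are undecidable for three bidders, even for almost independent priors.

**Theorem 5.** There is an almost independent prior for three bidders whose optimal revenue is rational and attained, but for which no optimal auction is computable and none is semialgebraic.

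**Theorem 6.** For two bidders, every polyhedral prior has an optimal auction that is deterministic and $\mathbb Q$-semialgebraic. The revenue problem is decidable.

Section 4 proves Theorems 4 and 5, except for the deterministic case of Theorem 4, which is in Appendix A. Section 5 proves Theorem 6.

## 4 Undecidability with 3 Bidders

We reduce from two-counter machines. A machine has finitely many locations, including $\mathrm{start}$, $\mathrm{stop}_0$ and $\mathrm{stop}_1$. At each location other than the two stop locations, it either increments a counter, or branches on whether a counter is zero and decrements it if it is not. Let $H_j$ be the set of those $a\in\mathbb N$ for which the run from $(\mathrm{start},a,0)$ reaches $\mathrm{stop}_j$.

For every partial computable $\{0,1\}$-valued function $\chi$ one can construct a machine such that $2^e\in H_j$ if and only if $\chi(e)=j$ [10]. Hence it is undecidable, given a machine, whether $0\in H_0$. Moreover, for some machine $H_0$ and $H_1$ are *recursively inseparable*: no decidable set contains one and avoids the other. Using such sets to exclude computable solutions is a classical device, see for example [11].

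We translate a machine into linear inequalities between Lipschitz functions, then into three-term inequalities between monotone functions, then into a packing problem, and finally into a prior.

### 4.1 From machines to Lipschitz systems

A *Lipschitz system* has finitely many unknowns, which range over the 1-Lipschitz functions $[0,1]\to[0,1]$. It has finitely many constraints
$$\textstyle\sum_kc_k\,h_k(\rho_kt)\ge at+b\qquad\text{for all }t\in[0,1],$$
where the $h_k$ are unknowns, all coefficients are rational, and $0<\rho_k\le1$.

We encode the counter values $(a,b)$ after $n$ steps by $2^{-a}3^{-b}5^{-n}$. Let $X$ be the set of all these codes. An instruction gives one or two *transitions* $(\ell,G,\rho,\ell')$. Such a transition is enabled at location $\ell$ if the code lies in the guard $G\subseteq X$. It multiplies the code by $\rho$ and moves to $\ell'$.

For the first counter, the increment, the zero branch and the decrement branch have guards $X$, $\{a=0\}$, $\{a\ge1\}$ and multipliers $\frac1{10},\frac15,\frac25$. For the second counter the guards are analogous and the multipliers are $\frac1{15},\frac15,\frac35$. We also treat the set $I=\{2^{-a}:a\in\mathbb N\}$ of inputs as a guard. Every guard $G$ is the closure of one number $g_G\in\{1,\frac12,\frac13\}$ under division by the primes in some set $\Pi_G\subseteq\{2,3,5\}$.

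The system $\Sigma$ has an unknown $d_G$ for every guard, unknowns $h_\ell^0,h_\ell^1$ for every location, and one more unknown $e$. For all guards, all transitions and $j\in\{0,1\}$, it has the constraints
$$d_G(g_Gt)\le1-t,\qquad d_G(t/p)\le d_G(t)\quad(p\in\Pi_G),\tag{1}$$
$$h^j_{\ell'}(\rho t)\ge\rho^2h^j_\ell(t)-d_G(t),\tag{2}$$
$$e(t)\ge t-\tfrac34,\qquad e(t/2)\ge\tfrac14e(t)-d_I(t),\tag{3}$$
$$h^0_{\rm start}(t)+h^1_{\rm start}(t)\ge e(t),\qquad h^j_{{\rm stop}_j}(t)\le0.\tag{4}$$
The system $\Sigma^+$ has the additional constraint $h^0_{\rm start}(t)\ge t-\frac34$.

**Lemma 7.**

1. $\Sigma$ is solvable. In every solution, $h^0_{\rm start}(2^{-a})$ is $0$ for $a\in H_0$, and is at least $4^{-a-1}$ for $a\in H_1$.
2. $\Sigma^+$ is solvable if and only if $0\notin H_0$.

*Proof.* Consider a solution of $\Sigma$. By (1), $d_G$ vanishes on $G$. By (3), $e(2^{-a})\ge4^{-a-1}$. If $h^j_{\rm start}(2^{-a})>0$, then (2) gives $h^j_\ell(x)>0$ for every location $\ell$ and code $x$ visited together on input $a$. By (4), it follows that $h^j_{\rm start}(2^{-a})=0$ for $a\in H_j$. The first part of (4) now gives the stated bounds. In particular, $\Sigma^+$ has no solution if $0\in H_0$.

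To construct solutions, consider for $x\in X$ the tent $\Delta_x(t)=(x^2/4-|t-x|)^+$. We claim that for every guard $G$ and $0<\rho\le 1$ with $\rho G\subseteq X$,
$$\rho^2\Delta_x(t)-\mathrm{dist}(t,G)\le\begin{cases}\Delta_{\rho x}(\rho t)&\text{if }x\in G,\\0&\text{if }x\notin G.\end{cases}\tag{5}$$
We may assume $|t-x|<x^2/4$. Codes are reciprocals of integers, so every other code is at distance at least $x^2/2$ from $x$, and hence more than $x^2/4$ from $t$. This settles the case $x\notin G$. If $x\in G$, then $\mathrm{dist}(t,G)=|t-x|$, and the left side is at most $\rho^2x^2/4-\rho|t-x|$. This proves (5).

Assign input $a$ to copy $1$ if $a\in H_0$, and to copy $0$ otherwise. Let $h^j_\ell$ be the supremum of $0$ and all tents $\Delta_x$ such that $(\ell,x)$ is visited on an input assigned to copy $j$. Let $e=\sup_{x\in I}\Delta_x$ and $d_G=\mathrm{dist}(\cdot,G)$. All these functions are 1-Lipschitz, and (1) is clear. Constraints (2) and (3) follow from (5) and $\Delta_1(t)=(t-\frac34)^+$. Constraint (4) holds because every input is assigned to a copy, and no input assigned to copy $j$ reaches $\mathrm{stop}_j$. If $0\notin H_0$, then $h^0_{\rm start}\ge\Delta_1$, so we have also solved $\Sigma^+$. ∎

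### 4.2 From Lipschitz systems to ternary systems

A *ternary system* has finitely many unknowns, which range over the nondecreasing functions $[0,1]\to[0,1]$. One distinguished unknown is required to be $0$. Every constraint has the form
$$u_1(L_1t)+u_2(L_2t)+u_3(L_3t)\bowtie1\qquad\text{for almost all }t\in[0,1],\tag{6}$$
where ${\bowtie}\in\{\le,\ge\}$, the $L_i$ are nonconstant affine maps of $[0,1]$ into itself, and $L_1,L_2$ are increasing. A solution is *small* if its functions are continuous and at most $\frac12$.

**Lemma 8.** From a Lipschitz system one can compute a rational $\kappa>0$ and a ternary system, with an unknown $u_h$ for every original unknown $h$, such that:

1. If the Lipschitz system is solvable, then the ternary system has a small solution.
2. For every solution of the ternary system, the functions $(u_h(t)-\frac13)/\kappa-t$ agree almost everywhere with a solution of the Lipschitz system.

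*Proof.* We first work with bounded nondecreasing real unknowns and the constants $0$ and $1$. Introduce an unknown $\lambda$, and unknowns $h',h''$ for every $h$. Require, almost everywhere,
$$2\lambda(t/2)=\lambda(t),\quad2\lambda\big(\tfrac{1+t}2\big)=1+\lambda(t),\quad h'+h''=2\lambda,\quad\lambda\le h'\le\lambda+1 .$$
In the original constraints, replace $h$ by $h'-\lambda$ and the term $at$ by $a\lambda(t)$.

A solution of the Lipschitz system gives the continuous solution $\lambda=t$, $h'=t+h$, $h''=t-h$, which we call *intended*. Conversely, the first two equations give $\|\lambda-t\|_\infty\le\frac12\|\lambda-t\|_\infty$, so $\lambda=t$ almost everywhere. Then both $h'$ and $2t-h'$ are nondecreasing outside a null set. Hence $h'-t$ agrees almost everywhere with a 1-Lipschitz function, and by continuity these functions solve the Lipschitz system.

Next we shorten the constraints. After clearing denominators and moving terms, each constraint compares two sums of terms $y(Lt)$ with $L$ increasing. The partial sums are nondecreasing, so we may name them by new unknowns. Every constraint then compares $y_1(L_1t)+y_2(L_2t)$ with some $y_3(t)$.

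Introduce an unknown $\tilde y_3$ with $y_3(t)+0+\tilde y_3(1-t)=0$. This is consistent with $\tilde y_3$ being nondecreasing. Replace $y_3(t)$ on the right by $\tilde y_3(1-t)$ on the left. Replace the constant $0$ by an unknown $z$ with $z+z+z=0$. Now every constraint compares a sum of three terms with zero, and all intended functions are bounded in absolute value by a computable integer $B\ge 1$.

Choose an odd $m$ with $2^{m-1}\ge B$. Add unknowns $c_0,\dots,c_m$ with $c_0=-2^m$ and $c_{k+1}+c_{k+1}+c_k=0$. Then $c_m=1$, and we use $c_m$ in place of the constant $1$.

Finally, put $\kappa=2^{-m}/3$ and substitute $u=\frac13+\kappa y$ for every unknown $y$. The constraints take the form (6), the unknown $c_0$ becomes the distinguished one, and the intended solution takes values in $[0,\frac12]$. We let $u_h$ be the unknown obtained from $h'$. ∎

### 4.3 From ternary systems to packing instances

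**Definition 9 (Packing instance).** A *packing instance* consists of sets $P_1,P_2,P_3\subseteq[4,5]^2$ and $T\subseteq[4,5]^3$, each a finite union of polytopes. A *solution* is a triple of measurable functions $w_i\ge0$ on $[4,5]^2$, with $w_i=0$ outside $P_i$, such that
$$W(v)=w_1(v_{-1})+w_2(v_{-2})+w_3(v_{-3})$$
is at most $1$ almost everywhere on $[4,5]^3$, and equals $1$ almost everywhere on $T$.

We describe instances by directed graphs. A vertex, called a *slot*, has a *colour* $i\in\mathbb Z/3$. It is a subinterval of $[4,5]$ on axis $i$, identified with $(0,1)$ by an increasing affine map. Slots of the same colour are disjoint.

An *arc* $S\to S'$ leads from colour $i$ to colour $i+1$. It has a polygon in $S\times S'$ as its *domain*, and it is *full* if the domain is $S\times S'$. The set $P_{i+2}$ is the union of the domains of these arcs, and $w_{SS'}$ denotes the restriction of $w_{i+2}$ to $S\times S'$. To *mark* a polytope is to add it to $T$. In this subsection, relations between functions hold almost everywhere.

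**Slot module.** A *main slot* $S$ comes with two private slots $S^-,S^+$ and full arcs $S^-\to S\to S^+$. No other arc meets $S^-$ or $S^+$. We mark $S^-\times S\times S^+$. Then $w_{S^-S}(r,s)+w_{SS^+}(s,t)=1$, so the two terms equal $\varphi_S(s)$ and $1-\varphi_S(s)$ for a function $\varphi_S$ with values in $[0,1]$. A *null slot* is a main slot whose arc $S^-\to S$ is omitted, so that $\varphi_S=0$.

For an arc $S\to S'$ between main slots, the condition $W\le1$ on $S^-\times S\times S'$ and on $S\times S'\times S'^+$ gives
$$0\le w_{SS'}(s,t)\le\min\{1-\varphi_S(s),\ \varphi_{S'}(t)\}.\tag{7}$$
Conversely, suppose that the private arcs carry $\varphi_S$ and $1-\varphi_S$, and that the other arcs satisfy (7). Then an arc entering a slot and an arc leaving it at the same point carry at most $1$ in total. So $W\le1$ can fail only at points that lie over the three domains of a directed triangle.

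**Comparison module.** Let $S\to S'$ be an arc between main slots with domain $P$. Marking $P\times S'^+$ forces $w_{SS'}=\varphi_{S'}$ on $P$. This value satisfies (7) exactly when $\varphi_S(s)+\varphi_{S'}(t)\le1$ on $P$. Marking $S^-\times P$ instead forces $w_{SS'}=1-\varphi_S$ on $P$. This value satisfies (7) exactly when $\varphi_S(s)+\varphi_{S'}(t)\ge1$ on $P$. So we can impose either inequality on any polygon.

**Wire module.** An *upper wire* from $S$ to $S'$ with map $L$ is a path $S=S_0\to\dots\to S_k=S'$ through fresh main slots, where $k\in\{2,4,6\}$ is chosen to fit the colours. Write $\chi_m=\varphi_{S_m}$ for even $m$ and $\chi_m=1-\varphi_{S_m}$ for odd $m$. Using comparison modules, we impose $\chi_{m-1}(s)\le\chi_m(t)$ on $\{s<t\}$ for $m<k$, and on $\{s<Lt\}$ for $m=k$. By Fubini's theorem,
$$\varphi_S(s)\le\varphi_{S'}(t)\qquad\text{for almost all }(s,t)\text{ with }s<Lt .$$
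A *lower wire* reverses all these inequalities, including those that define the domains. It gives $\varphi_S(s)\ge\varphi_{S'}(t)$ for $s>Lt$. For any nondecreasing $u$, both wires are satisfied by $\chi_0=\dots=\chi_{k-1}=u$ and $\chi_k=u\circ L$.

**Lemma 10.** From a ternary system one can compute a packing instance, with a main slot $S_u$ for every unknown $u$, such that:

1. If the system has a small solution, then the instance is solvable.
2. In every solution of the instance, the functions $\varphi_{S_u}$ agree almost everywhere with a solution of the system.

*Proof.* The slot of the distinguished unknown is a null slot. We join each $S_u$ to a fresh main slot $S'_u$ by an upper and a lower wire, both with the identity map.

For each constraint (6) we add a triangle $S_1\to S_2\to S_3\to S_1$ of fresh main slots, with coordinates $x,y,z$. The arc $S_1\to S_2$ is full.

- If $\bowtie$ is $\le$, the other two arcs have domains $\{y<z\}$ and $\{x<z\}$. As in the comparison module, we force each of the three arcs to carry the function $\varphi$ of its head. We join $S_{u_i}$ to $S_i$ by an upper wire with map $L_i$.
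- If $\bowtie$ is $\ge$, the other two arcs have domains $\{y>z\}$ and $\{x>z\}$. We mark $\{x>z,\ y>z\}$, and join $S_{u_i}$ to $S_i$ by a lower wire with map $L_i$.

These triangles are the only directed cycles of the graph.

(2) The two wires to $S_u'$ give $\varphi_{S_u}(s)\le\varphi_{S_u}(s')$ for almost all $s<s'$. So $\varphi_{S_u}$ agrees almost everywhere with a nondecreasing function $u$. As $u$ is continuous almost everywhere, an upper wire gives $\varphi_{S_i}\ge u_i\circ L_i$, and a lower wire gives $\varphi_{S_i}\le u_i\circ L_i$.

In a triangle of the first kind, $W\le1$ yields $u_1(L_1x)+u_2(L_2y)+u_3(L_3z)\le1$ for $x,y<z$. In a triangle of the second kind, $W=1$ and (7) show that the same sum is at least $1$ for $x,y>z$. Letting $x$ and $y$ tend to $z$ gives (6).

(1) Given a small solution, put $\varphi_{S_u}=\varphi_{S'_u}=u$ and $\varphi_{S_i}=u_i\circ L_i$, and fill in the wires as above. Abbreviate $\varphi_{S_i}$ to $\varphi_i$. Since $\varphi_i\le\frac12$, condition (7) on a triangle only asks that each arc carry a nonnegative value bounded by the function of its head.

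In a triangle of the first kind the values are prescribed. For $x,y<z$ their sum is at most $\varphi_1(z)+\varphi_2(z)+\varphi_3(z)\le1$. In a triangle of the second kind, put on the respective domains
$$w_{S_1S_2}=\varphi_2(y),\qquad w_{S_3S_1}=\varphi_1(z),\qquad w_{S_2S_3}=1-\varphi_1(z)-\varphi_2(y).$$
These values are nonnegative and sum to $1$. For $x>z$ we have $\varphi_1(z)\le\varphi_1(x)$. For $y>z$ the third value is at most $1-\varphi_1(z)-\varphi_2(z)\le\varphi_3(z)$. So (7) holds. ∎

### 4.4 From packing instances to priors

The revenue curve $R(p)=p\int_p^\infty\pi$ equals $p(34-p)$ on $[0,2]$, $p(70-19p)$ on $[2,3]$, and $p(16-p)$ on $[3,16]$. Hence
$$R\le64,\qquad R(2)=R(8)=64,\qquad R\le60\text{ on }[4,6].\tag{8}$$
Under the product prior, the seller is thus indifferent between the prices $2$ and $8$. We perturb the prior so that the price $2$ becomes slightly better on selected lines. These lines cross, and the bidders on them compete for the item.

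**Lemma 11.** From a packing instance one can compute an almost independent prior and a rational $K$ such that:

1. Every auction has revenue at most $K$.
2. If $\mathrm{Rev}(q)=K$, then the functions $\mathbf 1_{P_i}\int_3^4q_i(s,\cdot)\,ds$ form a solution. So do the functions $\mathbf 1_{P_i}\,q_i(4,\cdot)$.
3. If the instance has a solution, then some auction has revenue $K$. If the solution is $\{0,1\}$-valued, the auction can be chosen deterministic.

*Proof.* Define $g_i(v_{-i})=\mathbf 1_{P_i}(v_{-i})\int\mathbf 1_T(v)\,dv_i$ and $M_i=\int g_i$. With $b=\mathbf 1_{[5,6]}$, put
$$\theta_i(s,t)=g_i(s,t)-b(s)\!\int\! g_i(s',t)\,ds'-b(t)\!\int\! g_i(s,t')\,dt'+M_i\,b(s)b(t).$$
The natural perturbation is $\frac12\theta_i(v_{-i})\,(\mathbf 1_{[2,3]}-\mathbf 1_{[1,2]})(v_i)$. It is piecewise polynomial, but we need a piecewise constant one. We therefore represent the weight $g_i$ by the thickness of a layer, and cancel the side effects of this layer separately.

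*The prior.* The function $g_i$ is piecewise affine on polygons and takes values in $[0,1]$. Define
$$\eta_i(v)=\tfrac12\,\mathbf 1[\,2\le v_i\le2+g_i(v_{-i})\,]-\tfrac12\,\mathbf 1[\,2-g_i(v_{-i})\le v_i\le2\,].$$
It is piecewise constant on polytopes, and it is supported where $v_i\in[1,3]$ and $v_{-i}\in[4,5]^2$. Its integral along every $i$-line is zero.

We use the following operation. Let $\eta$ be a rational combination of indicators of polytopes $Q$ contained in $\{4\le v_j\le5\}$. Let $\mathsf S_j\eta$ be obtained by replacing each $Q$ by
$$\{v:\ 5\le v_j\le5+\text{length of the section of }Q\text{ over }v_{-j}\}.$$
Up to a null set this is again a polytope, and $\eta-\mathsf S_j\eta$ has integral zero along almost every $j$-line.

Let $\{i,j,k\}=\{1,2,3\}$. Let $\zeta$ be the positive part of $\eta_i$, and set $\zeta'=\zeta-\mathsf S_j\zeta$. Subtracting $\mathsf S_k\zeta'$ would cancel the integrals along $k$-lines, but need not preserve the cancellation along $j$-lines. We avoid this conflict by preparing the instance, as follows.

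Place a translated copy of each $g_i$ on each of the four unit squares of $[4,6]^2$, with alternating signs. That is, from now on let
$$\theta_i(s,t)=g_i(s,t)-g_i(s-1,t)-g_i(s,t-1)+g_i(s-1,t-1)$$
replace the function $\theta_i$ above, and let $\tilde\eta_i$ be the same alternating sum of translates of $\eta_i$ in the coordinates $v_{-i}$. Then $\tilde\eta_i$ is piecewise constant on polytopes, and its integral along every axis-parallel line vanishes. No further cancellation is needed. The three functions $\tilde\eta_i$ have disjoint supports, and $|\tilde\eta_i|\le\frac12$ almost everywhere. The prior is $34^{-3}f$, where
$$f(v)=\pi(v_1)\pi(v_2)\pi(v_3)+\varepsilon\sum_i\tilde\eta_i(v).$$
It is polyhedral and almost independent. We omit the factor $34^{-3}$ from now on.

*Revenue of a line.* For $0\le g\le1$, the integral over $[p,\infty)$ of $\frac12(\mathbf 1_{[2,2+g]}-\mathbf 1_{[2-g,2]})$ is $\frac12(g-|p-2|)^+$. The function $\frac p2(g-|p-2|)^+$ vanishes outside $[1,3]$, and has its maximum $g$ at $p=2$. Hence $\tilde\eta_i$ contributes to $R_i(p,v_{-i})$ exactly $\varepsilon\theta_i(v_{-i})$ at $p=2$, at most $\varepsilon\theta_i^+(v_{-i})$ for $p\le3$, and nothing for $p\ge3$.

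The other two perturbations contribute nothing unless $p\in[4,6]$, because their integrals along $i$-lines vanish. For $p\in[4,6]$ they contribute at most $6\varepsilon\le3$, which is absorbed by the slack in (8). Since $R(\max(p,8))=\int_p^\infty\pi(s)(2s-16)^+ds$, Lemma 2 applies with
$$\psi_i(v)=\pi(v_1)\pi(v_2)\pi(v_3)\,(2v_i-16)^++\varepsilon\,\theta_i^+(v_{-i})\,\mathbf 1_{[3,4]}(v_i).$$

*Parts 1 and 2.* Let $K_0=\int\pi(v_1)\pi(v_2)\pi(v_3)\max_i(2v_i-16)^+dv$ and $K=K_0+2\varepsilon|T|$. Both are rational. Put $\bar q_i=\int_3^4q_i(s,\cdot)\,ds$. By monotonicity, for $v\in[4,6]^3$,
$$\textstyle\sum_i\bar q_i(v_{-i})\le\sum_iq_i(4,v_{-i})\le\sum_iq_i(v)\le1 .\tag{9}$$
The function $\theta_i^+$ is the sum of $g_i$ and its translate to $[5,6]^2$. By the definition of $g_i$,
$$\sum_i\int g_i\bar q_i=\int_T\sum_i\mathbf 1_{P_i}(v_{-i})\,\bar q_i(v_{-i})\,dv\le|T| ,$$
and the translates obey the same bound. So $\mathrm{Rev}(q)\le K$. Equality forces $\sum_i\mathbf 1_{P_i}\bar q_i=1$ almost everywhere on $T$. Together with (9) and $\bar q_i\le q_i(4,\cdot)$, this proves part 2.

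*Part 3.* Take a Borel solution, and set $w_i$ to zero outside its Lebesgue points in $(4,5)^2$. Averaging over small cubes shows that now $W\le1$ everywhere. Copy each $w_i$ to $(5,6)^2$, and let it be zero elsewhere. Then $W\le1$ on all of $[4,6]^3$, since outside the two diagonal unit cubes at most one term is nonzero.

Start with the second-price auction with reserve $8$. It only uses prices of at least $8$, so it earns $K_0$. On every $i$-line with $v_{-i}\in[4,6]^2$, lower the price from $8$ to $2$ with probability $w_i(v_{-i})$. This affects only profiles at which the item was unsold. If two bidders gain a positive share at $v$, then $v\in[4,6]^3$ and the shares sum to $W(v)\le1$. So we obtain an auction. Its revenue is $K_0+\varepsilon\sum_i\int\theta_iw_i=K$, and it is deterministic if the $w_i$ are $\{0,1\}$-valued. ∎

### 4.5 Complete reduction

*Proof of Theorem 4 for the revenue problem.* Given a machine, apply Lemmas 8, 10 and 11 to $\Sigma^+$. Some auction has revenue at least $K$ if and only if $\Sigma^+$ is solvable. By Lemma 7, this holds if and only if $0\notin H_0$. ∎

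*Proof of Theorem 5.* Fix a machine for which $H_0$ and $H_1$ are recursively inseparable, and apply the same lemmas to $\Sigma$. As $\Sigma$ is solvable, the optimal revenue is $K$ and is attained.

Let $q$ be an optimal auction. The first solution in Lemma 11(2) yields a solution of $\Sigma$. Write $h$ for its component $h^0_{\rm start}$, and $S$ for the slot of $u_h$. Almost everywhere,
$$h(s)=\big(\tfrac23-w_{SS^+}(s,t)\big)/\kappa-s .$$
If $q$ is computable, we can therefore approximate the integral of $h$ over any rational interval. Since $h$ is 1-Lipschitz, we can then compute $h(2^{-a})$ with error less than $4^{-a-2}$. By Lemma 7(1), comparing the result with $2\cdot4^{-a-2}$ separates $H_0$ from $H_1$, a contradiction.

If $q$ is semialgebraic, we use the second solution in Lemma 11(2). The resulting $h$ is semialgebraic, so on some interval $(0,\delta)$ it is either identically zero or positive. By Lemma 7(1), one of $H_0,H_1$ is then finite. This again contradicts their inseparability. ∎

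## 5 Decidability with 2 Bidders

We rescale so that the prior is supported in $[0,1]^2$, and write $(x,y)$ for the two values. We apply three transformations, each of which preserves the optimal revenue:

1. from auctions to monotone curves (Section 5.1);
2. from monotone curves to curves with finitely many pieces, called chains (Section 5.2);
3. from chains to chains with algebraic vertices (Section 5.3).

Section 5.4 gives the algorithm.

### 5.1 Transformation 1: auctions to monotone curves

This step uses the marginal profit functions of [13]. That randomisation does not help with two bidders was shown in [6]. Define
$$\bar R_1(x,y)=\max_{p\ge x}R_1(p,y),\qquad\bar R_2(x,y)=\max_{p\ge y}R_2(p,x).$$

Finitely many horizontal lines cut the square into strips, each divided into trapezoids on which $f$ is constant. We set $R_1=0$ on these lines. On each trapezoid, $R_1(p,y)$ is $p$ times an affine function. The maximum that defines $\bar R_1$ is attained at $p=x$, on a side of a trapezoid, or at the vertex of a parabola. Each of these candidates for $p$ is affine in $(x,y)$ and is admissible on a polygon. The same holds for $\bar R_2$.

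Hence both functions are rational polynomials of degree at most two on the parts of a finite $\mathbb Q$-semialgebraic partition. The boundaries of the parts lie in a finite union $Z$ of rational lines and conics.

Let $m_1=-\partial_x\bar R_1$ and $m_2=-\partial_y\bar R_2$ outside $Z$, and let both be zero on $Z$. They are nonnegative, bounded and piecewise affine. We add lines to $Z$ so that the sign of $m_1-m_2$ is locally constant outside $Z$.

For a nondecreasing $\gamma:[0,1]\to[0,1]$, let $\alpha(y)=\inf(\{x:\gamma(x)>y\}\cup\{1\})$ and
$$\Phi(\gamma)=\int_0^1\bar R_1(\alpha(y),y)\,dy+\int_0^1\bar R_2(x,\gamma(x))\,dx=\int_{y<\gamma(x)}m_1+\int_{y>\gamma(x)}m_2 .\tag{10}$$

**Lemma 12.** Every $\gamma$ gives a deterministic auction with revenue $\Phi(\gamma)$, which is $\mathbb Q$-semialgebraic if $\gamma$ is. No auction earns more than $\sup\Phi$. Up to null sets, $\Phi$ has a greatest maximiser.

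*Proof.* Offer bidder 1 the least price $p\ge\alpha(y)$ that attains $\bar R_1(\alpha(y),y)$. Offer bidder 2 the least price $p\ge\gamma(x)$ that attains $\bar R_2(x,\gamma(x))$. Make no offer on lines that miss the square. A bidder wins if her value strictly exceeds her price. As $x>\alpha(y)$ implies $y<\gamma(x)$, at most one bidder wins. The revenue is $\Phi(\gamma)$.

Given any auction $q$, let $\hat q(x,y)=\sup\{q_1(x',y'):x'\le x,\ y'\ge y\}$. For such $x',y'$ we have
$$q_2(x,y)\le q_2(x,y')\le1-q_1(x,y')\le1-q_1(x',y').$$
So $q_1\le\hat q$ and $q_2\le1-\hat q$. Each set $\{\hat q>r\}$ is, within the square and up to a null set, the region below a nondecreasing function $\gamma_r$. Lemma 2 with $\psi_i=m_i$ gives $\mathrm{Rev}(q)\le\int_0^1\Phi(\gamma_r)\,dr$.

By Helly's selection theorem, the maximisers of $\Phi$ form a nonempty compact subset of $L^1$. This set is closed under pointwise maxima, because $\Phi(\gamma\vee\gamma')+\Phi(\gamma\wedge\gamma')=\Phi(\gamma)+\Phi(\gamma')$. A maximiser with the largest integral is therefore the greatest. ∎

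### 5.2 Transformation 2: monotone curves to chains

Up to an additive constant, $\Phi(\gamma)=\int_0^1C(x,\gamma(x))\,dx$, where $C(x,y)=\int_0^y(m_1-m_2)(x,s)\,ds$. The function $C$ is semialgebraic, because its integrand is polynomial on semialgebraic pieces. Maximising such an integral over monotone functions is a generalised ironing problem [16], here without concavity in $y$.

**Lemma 13.** Let $C$ be bounded and semialgebraic on $[0,1]^2$, and continuous in $y$. Let $\gamma$ be the greatest or the least maximiser of $\int_0^1C(x,\gamma(x))\,dx$ among nondecreasing functions $[0,1]\to[0,1]$. Then $\gamma$ agrees almost everywhere with a semialgebraic function.

*Proof.* By compactness, it suffices to prove this on both sides of every point. The reflection $(x,y)\mapsto(1-x,1-y)$ exchanges the two sides, and also exchanges greatest and least maximisers. So it suffices to treat right neighbourhoods.

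Translate so that the point is $0$ and $\gamma(0+)=0$, and let $[0,Y]$ be the remaining range of values. If $\gamma$ vanishes on a right neighbourhood of $0$, we are done. So assume that $\gamma(x)>0$ for $x>0$.

Let $\mu(x,b)$ be the greatest maximiser of $C(x,\cdot)$ on $[0,b]$ if $\gamma$ is greatest, and the least one if $\gamma$ is least. The set $E=\{(x,y):\mu(x,y)=y\}$ is semialgebraic, and
$$\mu(x,b)=\max\{y\le b:(x,y)\in E\}.\tag{11}$$
On some interval $(0,\delta)$ there are continuous, monotone, semialgebraic functions $0=r_0<\dots<r_k=Y$ such that each graph, and each open band between consecutive graphs, lies inside or outside $E$. We may assume that each $r_i$ with $i\ge1$ and $r_i(0+)=0$ is strictly increasing.

Let $j$ be the largest index such that $\gamma(x)\ge r_j(x)$ for arbitrarily small $x$. Then $r_j(0+)=0$ and $j<k$. Shrink $\delta$ so that $\gamma<r_{j+1}$ on $(0,\delta)$. If $r_{j+1}(0+)>0$, shrink it further so that $\sup\gamma<\inf r_{j+1}$ on this interval. Choose $x_0<\delta$ with $y_0:=\gamma(x_0)\ge r_j(x_0)$. Then $r_j<y_0$ on $(0,x_0)$. We define a function $\beta$ on $(0,x_0)$.

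- If the band between $r_j$ and $r_{j+1}$ lies in $E$, let $\beta=\min(r_{j+1},y_0)$. Then $\beta\ge\gamma$, and (11) gives $\beta(x)=\mu(x,\beta(x))$.
- Otherwise, let $\beta(x)=\mu(x,r_j(x))$. By (11), $\beta=r_i$ for a fixed $i\le j$, and $\beta(x)=\mu(x,\max(\gamma(x),r_j(x)))$.

In both cases $\beta$ is semialgebraic and nondecreasing, with values in $[0,y_0]$. Moreover, $\beta(x)=\mu(x,b)$ for some $b\ge\gamma(x)$.

Replacing $\gamma$ by $\beta$ on $(0,x_0)$ thus preserves monotonicity, and does not decrease the integrand at any point. So the new function is also a maximiser, and $C(x,\gamma(x))=C(x,\beta(x))$ almost everywhere on $(0,x_0)$. If $\gamma$ is greatest, the first fact gives $\beta\le\gamma$, and the second gives $\gamma\le\beta$ by the choice of $\mu$. If $\gamma$ is least, both inequalities are reversed. Hence $\gamma=\beta$ almost everywhere on $(0,x_0)$. ∎

The strictly increasing arcs in $Z$ are covered by finitely many graphs of continuous, strictly increasing, $\mathbb Q$-semialgebraic functions on closed intervals. We choose these graphs inside $Z$ and call them *branches*. A *chain* is a monotone path from $(0,0)$ to $(1,1)$ that consists of finitely many horizontal segments, vertical segments and parts of branches. It is the completed graph of a nondecreasing function, and by (10) its value is the integral of $\bar R_1\,dy+\bar R_2\,dx$ along it.

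**Lemma 14.** Some chain maximises $\Phi$.

*Proof.* Let $\gamma$ be the greatest maximiser. By Lemma 13, we can divide $[0,1]$ into finitely many intervals, inside each of which $\gamma$ is constant or is $C^1$ with positive derivative.

Suppose that an interior point of a piece of the second kind lies outside $Z$. We can add or subtract a small $C^1$ bump there and keep $\gamma$ monotone. If $m_1-m_2<0$ near the point, subtracting the bump increases $\Phi$. Otherwise, adding it gives a greater function whose value is no smaller. Both are impossible, so these pieces lie in $Z$. ∎

### 5.3 Transformation 3: chains to algebraic chains

A chain is *algebraic* if the endpoints of its pieces have algebraic coordinates.

**Lemma 15.** Some algebraic chain maximises $\Phi$.

*Proof.* Take an optimal chain and fix its pattern, that is, the kind of each piece and the branches used. The tuples of vertices that realise this pattern form a $\mathbb Q$-semialgebraic set $D$.

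A horizontal or vertical piece contributes to $\Phi$ a $\mathbb Q$-semialgebraic function of its endpoints, since $\bar R_1$ and $\bar R_2$ are piecewise polynomial. The part of a branch between abscissae $x$ and $x'$ contributes $F(x')-F(x)$, where $F$ is continuous and, outside finitely many algebraic points, has a continuous $\mathbb Q$-semialgebraic derivative. So $D$ splits into finitely many $\mathbb Q$-semialgebraic $C^1$ cells, on each of which $\Phi$ is $C^1$ with a $\mathbb Q$-semialgebraic differential.

The optimal tuple is a critical point of $\Phi$ on its cell, and the critical set is $\mathbb Q$-semialgebraic. Each connected component of this set is connected by piecewise $C^1$ paths, so $\Phi$ is constant on it. Each component also contains a point with algebraic coordinates. ∎

### 5.4 Solving the revenue problem

We use the following theorem of Baker [1, Theorem 3.1]. Let $\Lambda=\beta_0+\sum_k\beta_k\log\alpha_k$, where the $\beta_k$ and the nonzero $\alpha_k$ are given algebraic numbers and the determinations of the logarithms are fixed. Then one can compute $\delta>0$ such that $\Lambda=0$ or $|\Lambda|>\delta$. In particular, the sign of a real number of this form is computable.

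*Proof of Theorem 6.* The first statement follows from Lemmas 12 and 15.

After subdivision at algebraic points, the value of an algebraic chain is a sum of integrals of rational polynomial forms along arcs of lines and conics with algebraic endpoints. Such arcs have rational parametrisations with algebraic coefficients. Partial fractions then express $\Phi-K$ effectively in the form $\Lambda$. So we can compare the value of an algebraic chain with any rational number.

Let $M$ be a rational bound on $|m_1-m_2|$. Let $\Phi_k$ be the best value of a monotone staircase in the grid of mesh $1/k$. Every nondecreasing $\gamma$ is within $L^1$-distance $2/k$ of such a staircase, so $\Phi_k\le\max\Phi\le\Phi_k+2M/k$. We run two searches in parallel:

- Enumerate the algebraic chains, and accept if one has value at least $K$.
- Enumerate $k=1,2,\dots$, and reject if $\Phi_k+2M/k<K$.

Either answer is correct. If $\max\Phi\ge K$, the first search terminates by Lemma 15. Otherwise the second search terminates. ∎

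## 6 Conclusion and Future Work

We have shown that Myerson's solution has no effective extension to three correlated bidders, however weak the correlation. For two bidders, every polyhedral prior has an optimal auction with a finite algebraic description, and the revenue problem is decidable.

Our negative results concern exact optimality and do not obstruct approximation. The reduction uses slanted faces, so it leaves open the case of densities that are constant on the cells of a rectangular grid. We also do not know whether the optimality of a given semialgebraic auction can be decided. For two bidders our proof gives no bound on the number of pieces, and hence none on the running time.

## Appendix A: Undecidability for Deterministic Auctions

By Lemma 11, it suffices to compute from a two-counter machine a packing instance that has a $\{0,1\}$-valued solution if and only if the machine runs forever from zero counters.

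### A.1 Multiplicative programs

A *multiplicative program* has finitely many locations, and finitely many registers with positive rational initial values. Its instructions are assignments $x:=\rho y$ with a positive rational $\rho$, branchings on $x<y$, and stop. It is *tame* if, along its run, all registers stay in $[\frac12,8]$ and no comparison is between equal values.

Tame programs simulate two-counter machines. Following an idea of Miller [9], we store the counters in an irrational rotation. On $[1,6)$, let $\Gamma(x)=2x$ if $x<3$, and $\Gamma(x)=x/3$ otherwise. In logarithmic coordinates this is the rotation by $\log2$ of a circle of length $\log6$, so its orbits are dense and never repeat. The maps $\Gamma$ and $\Gamma^{-1}$ are computed by comparison with constant registers holding $3$ and $2$. A counter value $c$ is stored as $\Gamma^c(5)$.

For zero tests we keep registers $l<5<r$, $y$ and $z$, with initial values $l=\frac78$, $r=7$, $y=\frac72$ and $z=5$. Before each simulated step we set $z:=\Gamma(z)$. If then $l<z<r$, we repeat $y:=\Gamma(y)$ until $y$ lies strictly between $5$ and $z$, and we move the endpoint of $(l,r)$ on that side to $y$.

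At step $n$, the interval $(l,r)$ thus contains $5$ but none of $\Gamma(5),\dots,\Gamma^n(5)$. So a counter is zero exactly when its register lies in $(l,r)$. No comparison is a tie: we always have $z\ne5$ when they are compared, and in every other comparison the two values differ in the exponent of $5$ or of $7$.

### A.2 Signals

We use the coordinate $\tau=-\log_2s\in(0,\infty)$ on each slot. Bounds on coordinates, or on their differences, by logarithms of rationals then define rational polytopes. A *signal* is a main slot $S$ together with a sign. It denotes the Boolean function $\varphi_S$ if the sign is positive, and $1-\varphi_S$ if it is negative.

Let $A$ and $B$ be signals of different colours. The comparison module imposes, on any polygon, the implication $A(\tau)\Rightarrow B(\tau')$ if the signs differ. If the signs agree, it imposes either of the clauses $A(\tau)\vee B(\tau')$ and $\neg A(\tau)\vee\neg B(\tau')$.

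A *gate* $(A,B\to C)$ joins signals of three different colours, with $A,B$ positive and $C$ negative, by three full arcs. Gates may share an arc. With $\tau,\tau',\tau''$ the coordinates of $A,B,C$, we mark $\{\tau<\tau''<\tau'<\tau+1\}$. By (7), the three functions $\varphi$ cannot all be equal on this set. That is,
$$A(\tau)\wedge B(\tau')\ \Rightarrow\ C(\tau'')\qquad\text{and}\qquad C(\tau'')\ \Rightarrow\ A(\tau)\vee B(\tau').\tag{12}$$

Conversely, suppose that Boolean signals satisfy all imposed conditions. Give each arc $S\to S'$ between main slots the value $(1-\varphi_S)\varphi_{S'}$ on its domain. This satisfies (7) and agrees with the values forced by the comparison modules. On any triangle the values sum to at most $1$. On a full triangle they sum to $1$ unless the three functions $\varphi$ are equal. So we obtain a $\{0,1\}$-valued solution.

### A.3 Shift module

The module $\mathrm{Shift}(A,F,B,c)$ has positive signals $A,B$ of colour $1$, and a positive signal $F$ of colour $2$ or $3$. It uses four fresh signals. The signals $C$ and $E$ are negative and have the remaining colour. The signal $U$ is positive of colour $1$, and $V$ is positive of the colour of $F$. We impose the gates $(A,F\to C)$ and $(U,V\to E)$, and the implications

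- $C(\tau)\Rightarrow U(\tau')$ for $0<\tau'-\tau<1$;
- $C(\tau)\Rightarrow V(\tau')$ for $-3<\tau'-\tau<-2$;
- $E(\tau)\Rightarrow B(\tau')$ for $c<\tau'-\tau<c+1$.

A signal has a *pulse at* $\xi$ if it is true almost everywhere on $(\xi,\xi+10)$. Suppose that $A$ has a pulse at $\xi>3$, and that $F$ is true almost everywhere on $(\xi,\xi+12)$. Then $C,U,V,E$ are forced in turn to be true almost everywhere on
$$(\xi,\xi+11),\qquad(\xi,\xi+12),\qquad(\xi-3,\xi+9),\qquad(\xi,\xi+9),\tag{13}$$
and $B$ has a pulse at $\xi+c$.

Conversely, consider the *windows* $J_n=(100n+40,100n+70)$. Suppose that $A$ is true exactly on some pulses, at most one per window, each at a position in $100n+[49,53]$. Suppose also that $F$ is constant on each window. Call a pulse of $A$ *active* if $F$ is true on its window, and assume that $B$ has a pulse at $\xi+c$ for every active pulse at $\xi$.

Let $C,U,V,E$ be true exactly on the intervals (13) of the active pulses. The three implications and the first half of (12) are then immediate. For the second half of (12) in the first gate, $C(\tau'')$ puts $\tau'$ in a window where $F$ is true. In the second gate, let $\tau''\in(\xi,\xi+9)$. If $U(\tau)$ is false, then $\tau\le\xi$, so $\xi<\tau'<\xi+1$ and $V(\tau')$ is true. So the module is satisfied.

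### A.4 Complete reduction

Given a tame program, take a positive signal $A_{\ell,x}$ of colour $1$ for every location $\ell$ and register $x$. If the program is at $\ell$ at step $n$, this signal is meant to have a pulse at $\xi_x=100n+50+\log_2x$. The signals of the stop locations are null slots. We force the initial pulses by clauses $A\vee O$, where $O$ is a positive null slot of colour $2$.

Two positive signals $F^0$ and $F^1$, of colours $2$ and $3$, select a branch at each step. We impose $F^0(\tau)\vee F^1(\tau')$ for $|\tau-\tau'|<30$. Hence on each window one of them is true almost everywhere.

Let $\ell$ be a location with successors $\ell_0$ and $\ell_1$, which are equal if $\ell$ is an assignment. For each $j\in\{0,1\}$ and each register $x$ we add
$$\mathrm{Shift}(A_{\ell,y},\ F^j,\ A_{\ell_j,x},\ 100+\log_2\rho),$$
where the instruction sets $x:=\rho y$. For an unchanged register we take $y=x$ and $\rho=1$.

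Suppose that $\ell$ is a comparison whose branch $j$ is to be taken when $x<y$. Let $V$ be the signal of that name in the module for $\ell$, $j$ and $x$. We impose
$$\neg V(\tau)\vee\neg A_{\ell,y}(\tau')\qquad\text{for }9<\tau-\tau'<30 .\tag{14}$$
For the other branch we do the same with $x$ and $y$ exchanged. The intervals $(\xi_x-3,\xi_x+9)$ and $(\xi_y,\xi_y+10)$ violate (14), on a set of positive measure, exactly when $\xi_x>\xi_y$.

Consider a $\{0,1\}$-valued solution. We show by induction that the intended pulses of every step are present. At step $n$, some $F^j$ is true almost everywhere on $J_n$. If the instruction is a comparison, then (14) and tameness show that $j$ is the correct branch. The shift modules then produce the pulses of step $n+1$. As the signals of the stop locations vanish, the program never stops.

Conversely, suppose that the program never stops. Let each $A_{\ell,x}$ be true exactly on its intended pulses. Let $F^j$ be false exactly on the windows of the steps at which branch $j$ is not taken, where assignments take branch $0$. Distinct windows are at distance at least $70$, so the clause on $F^0$ and $F^1$ holds, and so does (14). The shift modules can be satisfied as shown in A.3. This gives a $\{0,1\}$-valued solution, and completes the proof of Theorem 4. ∎
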